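\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Dev}{Dev}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\mg}{\widehat{\Gamma}}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\CX}{\mathcal X}

\title{Isomorphism Testing for Graphs Excluding Small Topological Subgraphs by Reduction to Bounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

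\begin{abstract}
We show that isomorphism of $n$-vertex graphs containing no subdivision of $K_h$ can be decided in time $h^{O(\log h)}n^{O(1)}$. This covers all graphs that exclude an $h$-vertex minor, for which the earlier bounds were $n^{\polylog(h)}$ and $f(h)n^{O(1)}$ with an unspecified function $f$. Our contribution is a reduction to isomorphism of graphs of maximum degree $(h+\log n)^{O(1)}$. The time bound follows by combining it with the recent bounded-degree algorithm of Ye, Chu and Lin.
\end{abstract}

\section{Introduction}

No polynomial-time algorithm is known for the Graph Isomorphism Problem. Babai \cite{Babai16} solved it in quasipolynomial time. Recent preprints lower the bound to $n^{O(\log n)}$ \cite{HJ26} and then to $n^{o(\log n)}$ \cite{GI26}.

Much more can be said about sparse graphs. The problem is in polynomial time for graphs of bounded degree \cite{Luks82}, for graphs excluding a fixed minor \cite{Pon91}, and for graphs excluding a fixed topological subgraph \cite{GM15}. The third family contains the first two. In all three algorithms the exponent grows with the parameter.

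This dependence has been improved in two ways. The first makes the exponent polylogarithmic. It was carried out for the degree in \cite{GNS23} and for tree-width in \cite{Wiebking20}. Grohe, Neuen and Wiebking \cite{GNW23} obtained $n^{\polylog(h)}$ for graphs excluding $K_h$ as a minor, and Neuen \cite{Neuen24} extended their bound to topological subgraphs. The second way removes the parameter from the exponent. Lokshtanov, Pilipczuk, Pilipczuk and Saurabh \cite{LPPS22} obtained $f(h)n^{O(1)}$ for excluded minors, with $f$ not known to be computable. For the degree, both improvements have just been achieved together.

\begin{theorem}[Ye, Chu and Lin {\cite[Theorem 1]{YCL26}}]\label{thm:ycl}
Isomorphism of $n$-vertex graphs of maximum degree $d$ can be decided deterministically in time $d^{O(\log d)}n^{O(1)}$.
\end{theorem}

We obtain the same bound for the largest of the three families.

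\begin{theorem}\label{thm:main}
Isomorphism of $n$-vertex graphs that exclude $K_h$ as a topological subgraph can be decided deterministically in time $h^{O(\log h)}n^{O(1)}$.
\end{theorem}

In particular, the bound holds for graphs that exclude an $h$-vertex graph as a minor. So it improves the isomorphism tests of \cite{GNW23,Neuen24,LPPS22} simultaneously. Graphs of maximum degree $h-2$ contain no subdivision of $K_h$, and so any better dependence on $h$ would also improve Theorem~\ref{thm:ycl}. A bound of $2^{O((\log h)^{2-\varepsilon})}n^{O(1)}$ would improve the best known bound for arbitrary graphs.

What we prove in this paper is the following reduction.

\begin{theorem}\label{thm:reduction}
Isomorphism of $n$-vertex graphs that exclude $K_h$ as a topological subgraph can be decided deterministically in time $h^{O(\log h)}n^{O(1)}$, given an oracle for isomorphism of graphs of maximum degree $(h+\log n)^{O(1)}$.
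\end{theorem}

Theorem~\ref{thm:main} follows from Theorems~\ref{thm:ycl} and~\ref{thm:reduction}, because $(\log n)^{O(\log\log n)}=n^{o(1)}$. Theorem~\ref{thm:ycl} comes from a recent preprint. We use only its statement, as reported in \cite{ADS26,GI26}, and Theorem~\ref{thm:reduction} does not depend on it. Implementing the oracle by the independent algorithm of \cite{ADS26} gives a quantum algorithm with the same running time. The reduction uses one other recent result, the string isomorphism test of \cite{HJ26}. With Babai's test in its place, the factor $h^{O(\log h)}$ in Theorem~\ref{thm:reduction} becomes $2^{\polylog(h)}$.

We use the invariant decomposition of \cite{GNW23,Neuen24} unchanged. Its separators have fewer than $h$ vertices. After one vertex is fixed, the automorphisms of a bag form a group with small composition factors. Three obstacles lie between this decomposition and an oracle for graphs of small degree.

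First, a group with small composition factors does not come with an invariant connected graph of small degree. We construct one from a \emph{ladder}, a sequence of subgroups that may go up as well as down in small steps. Ladders were introduced by Schmalz \cite{Schmalz90} for enumerating double cosets. We show that ladders of polynomial size exist, up to a factor quasipolynomial in the parameter. Since the graph can be rebuilt from the group at any time, its size does not compound during the algorithm.

Second, a huge number of components may be attached to one separator. This case contains isomorphism of hypergraphs with $k<h$ vertices and $m$ hyperedges. The known bounds $2^{O(k)}$ \cite{Luks99} and $(k+m)^{\polylog(k)}$ \cite{Wiebking20} are both too weak for us. We organize the components in an invariant acyclic graph of small out-degree. The key tool is the Ray-Chaudhuri--Wilson inequality. It guarantees that a failure of symmetry is already visible on subsets whose number is polynomial in $m$.

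Third, the permutations that a component allows on its separator may form an arbitrary group, for which we have no small gadget. So we keep the component itself, and we use the Frattini argument to discard the automorphisms that are not needed on the separator.

\paragraph{Organization of the Paper.}
Section~\ref{sec:prelim} fixes notation and collects known results. Section~\ref{sec:ladders} constructs ladders and contains the only use of the oracle. Section~\ref{sec:diagrams} deals with hyperedges and cosets. Theorem~\ref{thm:reduction} is proved in Section~\ref{sec:iso}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary, $[n]=\{1,\dots,n\}$, and the parameters $d,h,k$ are at least $2$. Maps are composed from left to right. We write $\theta[A]$ for the restriction of a map $\theta$ to $A$, and use the same notation for sets of maps.

\subsection{Graphs and Structures}

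Graphs are finite and simple and may be vertex-colored. A graph \emph{excludes $K_h$ as a topological subgraph} if none of its subgraphs is a subdivision of $K_h$. This holds for every graph without a $K_h$ minor.

A \emph{structure} is a finite set with a coloring of its ordered triples. The color of an element $x$ is that of $(x,x,x)$. Relations of arity at most three are added to a structure by refining the coloring.

\subsection{The Closure Operator}

Let $G$ be a graph, possibly with a coloring $\chi$ of its vertex pairs, and let $X\subseteq V(G)$. Start with the partition of $V(G)$ into the singletons of $X$ and the color classes of the remaining vertices. Apply rounds of Color Refinement until the partition is stable. In one round, two vertices of a part stay together if, for every part, they have the same number of pairs of each kind (adjacency and colors) leading into it. Then split all parts of size at most $t$ into singletons. Repeat until nothing changes. The \emph{closure} $\cl_t^{(G,\chi)}(X)$ consists of the vertices that end up in singleton parts.

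\begin{theorem}\label{thm:closure}
There is $t=h^{O(1)}$, $t\ge 3h^3$, such that the following holds for all graphs $G$ excluding $K_h$ as a topological subgraph.
\begin{enumerate}[label=(\alph*)]
\item \textup{\cite[Theorem 4.1]{GNW23}} For every $X\subseteq V(G)$, each component $Z$ of $G-\cl_t^G(X)$ satisfies $|N(Z)|<h$.
\item \textup{\cite{Neuen24}} If $G$ is connected, one can compute in polynomial time an isomorphism-invariant pair-coloring $\chi$ and an isomorphism-invariant set $X\neq\emptyset$ such that $X\subseteq\cl_t^{(G,\chi)}(\{v\})$ for all $v\in X$.
\end{enumerate}
\end{theorem}

\subsection{Group Theory}

Permutation groups are given by generators. The pointwise stabilizer of $A$ in $\Gamma$ is $\Gamma_{(A)}$. The class $\mg_d$ consists of the groups whose composition factors embed into $S_d$. It is closed under subgroups, quotients and extensions. It contains every group whose orbits have size at most $d$, and the vertex stabilizers of connected graphs of maximum degree $d$ \cite{Luks82}.

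Orbits, block systems, point stabilizers, kernels, preimages, composition series and socles can be computed in polynomial time \cite{Seress03,KL90}. So can the natural action of an alternating group, Sylow subgroups, the normalizer of a Sylow subgroup of a normal subgroup, and a complement to a normal Hall subgroup \cite{Kantor85,Kantor90,KL90}. A subgroup of index $w$ can be intersected with any other subgroup in time polynomial in $w$ and the degree.

We use three consequences of the classification of finite simple groups. Simple groups are generated by two elements. Their maximal subgroups are generated by four elements \cite{BLS13}. A simple subgroup of $S_d$ that is not isomorphic to an alternating group has order $d^{O(\log d)}$ \cite{Maroti02}.

\begin{theorem}[\cite{HJ26}]\label{thm:hj}
String isomorphism under a permutation group of degree $k$, and hence the intersection of two cosets in $S_k$, can be computed in time $k^{O(\log k)}$.
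\end{theorem}

A \emph{labeling coset} of a set $A$ is a set $\Lambda=\rho\Theta$, where $\rho\colon A\to[|A|]$ is a bijection and $\Theta\le S_{|A|}$. Its automorphism group is $\Aut(\Lambda)=\rho\Theta\rho^{-1}$. A group on an ordered set has a canonical generating set that can be computed in polynomial time. Hence every choice that we make from such a group $\Theta$ can be assumed to depend on $\Theta$ only.

\paragraph{Running Times.}
An algorithm is \emph{$d$-efficient} if, on inputs of size $n$, it runs in time $d^{O(\log d)}n^{O(1)}$ with an isomorphism oracle for graphs of maximum degree $(d+\log n)^{O(1)}$. It remains $d$-efficient if it calls $(d+\log n)^{O(1)}$-efficient subroutines. We nest such calls only to constant depth. By the usual gadgets and individualization, the oracle also yields generators for the automorphism group of a vertex- and edge-colored graph of such degree.

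\section{Group-Theoretic Techniques for Reducing the Degree}\label{sec:ladders}

\subsection{Subgroup Ladders}

A \emph{ladder} from $\Gamma$ to $\Delta\le\Gamma$ is a sequence $\Gamma=K_0,\dots,K_\ell=\Delta$ of subgroups of $\Gamma$ such that, of any two consecutive members, one contains the other. Its \emph{step} is the largest index between consecutive members. Its \emph{size} is $\sum_i|\Gamma:K_i|$. We use the following operations.

\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} Taking images or preimages under an epimorphism, or intersecting all members with one subgroup, increases neither the step nor the size.
\item\label{L2} Suppose a ladder of size $s$ ends in a subgroup of $\Delta$. Appending its intersection with $\Delta$ in reverse order gives a ladder to $\Delta$ with the same step and size at most $(1+|\Gamma:\Delta|)s$.
\item\label{L3} If $\Gamma\in\mg_d$ and $E$ is a subnormal subgroup of index $w$, there is a descending ladder to $E$ of step at most $d$ and size at most $2w$.
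\end{enumerate}

For \ref{L3}, take a composition series through $E$. In each factor above $E$, find a proper subgroup of least index by trying all quadruples of generators. This gives a faithful action of degree at most $d$, and we follow a chain of point stabilizers. The time is polynomial in $w$ and the degree of $\Gamma$.

The next lemma describes the linear groups that are too large for \ref{L3}. A linear group is \emph{primitive} if it is irreducible and permutes the summands of no proper direct sum decomposition.

\begin{lemma}\label{la:linear}
There is a constant $c$ such that every primitive linear group $H\le\GL(W)$ over $\mathbb F_p$ with $H\in\mg_d$ satisfies one of the following.
\begin{enumerate}[label=(\alph*)]
\item $|H|\le d^{c\log d}|W|^c$.
\item $H$ has a subnormal subgroup $E\cong\Alt(a)$ of index at most $|W|^c$, where $7\le a\le d$ and $2^{a-2}\le|W|$. The group $E$ fixes no nonzero vector, and each $3$-cycle of $E$ fixes pointwise a subspace of index at most $a^4$.
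\end{enumerate}
\end{lemma}

\begin{proof}
Write $W=\mathbb F_q^r$ with $q$ maximal such that $H$ is semilinear. Then $H^0=H\cap\GL_r(q)$ is absolutely irreducible and has index at most $\log q$. Liebeck and Shalev \cite[Theorem 1]{LS14} prove that either $H^0$ has bounded base size, which gives (a), or
\[H^0\le H_0\otimes H_1\otimes\dots\otimes H_s .\]
Here $H_0$ has bounded base size. Each other $H_i$ is a symmetric group on its fully deleted permutation module, or the normalizer of an insoluble classical group over a subfield on its natural module. Moreover, $H^0$ contains the corresponding alternating and classical groups.

Let $r_1\ge\dots\ge r_s\ge2$ be the dimensions of $H_1,\dots,H_s$. Then $\sum_{i\ge2}r_i^2\le r_1\prod_{i\ge2}r_i\le r$, so $\prod_{i\ge2}|H_i|\le|W|$. Hence $|H|\le|W|^{O(1)}|H_1|$. If $H_1$ is classical, its order is at most $q$ times a fixed power of the order of a simple classical composition factor of $H$. This gives (a).

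So let $H_1=\Sym(a)$ and $E=\Alt(a)\trianglelefteq H^0$. If $a\le6$ or $a!\le|W|$, we again have (a). Otherwise, $W$ is a direct sum of $b$ copies of the fully deleted permutation module of $E$ over $\mathbb F_p$. This module is irreducible of dimension at least $a-2$. From $p^{b(a-2)}\le|W|<a^a$ we get $p^b\le a^2$. The fixed space of a $3$-cycle has codimension at most $2$ in each copy. This proves (b).
\end{proof}

\begin{lemma}\label{la:ladder}
Let $\Gamma\in\mg_d$ be transitive of degree $n$, and let $\Delta$ be a point stabilizer. A ladder from $\Gamma$ to $\Delta$ of step $(d+\log n)^{O(1)}$ can be computed in time $d^{O(\log d)}n^{O(1)}$. Its size obeys the same bound.
\end{lemma}

\begin{proof}
Call a number \emph{moderate} if it is $d^{O(\log d)}n^{O(1)}$. A maximal chain of blocks gives a chain of at most $\log n$ maximal subgroups from $\Gamma$ down to $\Delta$. By \ref{L1}, it suffices to treat a primitive group $G\in\mg_d$ of degree at most $n$, with point stabilizer $M=G_\omega$.

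\emph{Reduction to one factor.}
Let $N$ be a minimal normal subgroup of $G$, so that $G=MN$. We write $N=N_1\times\dots\times N_\ell$ with factors permuted by $M$. If $N$ is nonabelian, we take its simple factors. If $N$ is abelian, it is an irreducible $M$-module, and we take a system of imprimitivity with $\ell\ge1$ maximal. To find it, compute for each nonzero vector the components of the linear matroid on its $M$-orbit. Their spans form a system of imprimitivity, which refines every system that has the vector in one of its summands. In both cases $\ell\le\log n$; for nonabelian $N$ this follows from the O'Nan--Scott Theorem \cite[Chapter 4]{DM96}.

Let $M_j$ be the stabilizer in $M$ of the set $\{N_1,\dots,N_j\}$. Put $M_j'=M_{j-1}\cap M_j$ and $R_j=N_{j+1}\cdots N_\ell$. Then $M_0R_0=G$, $M_\ell R_\ell=M$, and
\[M_{j-1}R_{j-1}\;\ge\;M_j'N_jR_j\;\ge\;M_j'R_j\;\le\;M_jR_j .\]
All these groups have index at most $\ell2^\ell n$ in $G$, and the two outer inclusions have index at most $\ell$. It remains to bridge the middle inclusion.

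Let $H$ be the normalizer of $N_j$ in $M$, and suppose we have a ladder from $HN_j$ to $H$. Its intersection with $M_j'N_j$ ends in $M_j'(H\cap N_j)=M_j'$. Multiplying by $R_j$ gives the required bridge, by \ref{L1}. So we need a ladder of moderate size from the group $L$ induced by $HN_j$ on the orbit $\omega^{N_j}$ to its point stabilizer. If $|L|$ is moderate, \ref{L3} with $E=1$ and \ref{L2} provide it. Assume from now on that this is not the case.

\emph{The factor is nonabelian.}
Let $T=N_j$. The centralizer of $T$ in $H$ acts trivially on $\omega^T$, so $|L|\le|T||\Aut(T)|\le|T|^3$. Therefore $T\cong\Alt(a)$ with $7\le a\le d$, and $|T|>n$. By the O'Nan--Scott Theorem, $G$ is almost simple or of product action type, and $L$ is primitive with socle $T$. So $L$ is $\Alt(a)$ or $\Sym(a)$, and the point stabilizer is a maximal subgroup.

This subgroup is not primitive on $[a]$, since otherwise Bochert's bound \cite[Theorem 3.3B]{DM96} gives $a!\le n^{O(1)}$. Hence it is the stabilizer of a subset, or of a partition into $b$ equal parts of size at least $2$. In the latter case $b!\le n$. In both cases it contains $L\cap Y$ for a Young subgroup $Y=\Sym(A_1)\times\dots\times\Sym(A_b)$ of index at most $n^2$ in $\Sym(a)$.

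Number the points so that $A_1,\dots,A_b$ are consecutive intervals of nondecreasing length. For $0\le i\le a-|A_b|$, let $Y_i$ be the group stabilizing each of the sets $A_1\cap[i],\dots,A_b\cap[i]$. This sequence leads from $\Sym(a)$ to $Y$. The intersection of two consecutive members has index at most $a$ in both. Also $|\Sym(a):Y_i|\le|\Sym(a):Y|$, because every part but the last contains at most half of the points outside the earlier parts. We insert the intersections and apply \ref{L1} and \ref{L2}.

\emph{The factor is abelian.}
Now $L=W\rtimes\bar H$, where $W=N_j$. The linear group $\bar H$ is primitive by the maximality of $\ell$. So Lemma~\ref{la:linear}(b) applies, and we find $E$ among the simple factors of the socle of $\bar H$. By \ref{L3} we descend from $L$ to $WE$.

Let $W_i$ be the fixed space of $\Alt([i])\le E$, let $E_i$ be the stabilizer of the set $[i]$ in $E$, and put $E_i'=E_{i-1}\cap E_i$. Then $W_0E_0=WE$, $W_aE_a=E$, and
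\[W_{i-1}E_{i-1}\;\ge\;W_{i-1}E_i'\;\ge\;W_iE_i'\;\le\;W_iE_i .\]
The outer inclusions have index at most $a$. The middle one has index at most $a^4$, since $\Alt([i])$ is generated by $\Alt([i-1])$ and at most one $3$-cycle. All these groups have index at most $a2^a|W|\le|W|^{O(1)}$ in $WE$. We finish with \ref{L2}.
\end{proof}

\subsection{Computing Automorphisms with the Oracle}

A \emph{diagram} for a finite nonempty set $J$ is a directed acyclic graph with a single source whose sinks are the elements of $J$. Its nodes may be colored. For a structure $\CS$ on $X$ and a diagram $R$ for $X$, we write $\CS\cup R$ for the structure that carries both.

\begin{theorem}\label{thm:sandwich}
Given a structure $\CS$ on $X$ and a $\mg_d$-group $\Gamma\le\Sym(X)$, a $d$-efficient algorithm computes
\begin{enumerate}[label=(\alph*)]
\item a diagram $R$ for $X$, with all in- and out-degrees $(d+\log|X|)^{O(1)}$, to which the action of $\Gamma$ extends, and
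\item the group $\Aut(\CS\cup R)$.
\end{enumerate}
The restriction $\Gamma'$ of this group to $X$ satisfies $\Gamma\cap\Aut(\CS)\le\Gamma'\le\Aut(\CS)$. In particular, $\Gamma'=\Aut(\CS)$ whenever $\Aut(\CS)\le\Gamma$.
\end{theorem}

\begin{proof}
For each orbit of $\Gamma$, take a ladder $K_0,\dots,K_\ell$ to a point stabilizer. Create one node for every $i$ and every right coset of $K_i$, and add the arcs $K_i\gamma\to K_{i+1}\gamma$. Identify the last layer with the orbit. Finally, add a directed path with one node per orbit, each pointing to the node $K_0$ of its orbit. Color the nodes by their layers. This is $R$, and $\Gamma$ acts on it by right multiplication.

Let $R^*$ be the Cartesian product of three copies of the undirected graph underlying $R$. Color each edge by the coordinate that it changes. Color each vertex $(x,y,z)$ by its equality pattern and by its color in $\CS\cup R$.

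Since $R$ is connected, two vertices agree in coordinate $i$ if and only if they are joined by a path without edges of color $i$. So every automorphism of $R^*$ acts coordinatewise. It preserves the diagonal, and hence acts by the same permutation in all coordinates. Thus $\Aut(R^*)$ is $\Aut(\CS\cup R)$ in its diagonal action. The graph $R^*$ has maximum degree $(d+\log|X|)^{O(1)}$, so the oracle computes this group. The inclusions follow from (a).
\end{proof}

\subsection{Adding New Elements}

A structure $\CT$ on $X\uplus Y$ \emph{extends} a structure $\CS$ on $X$ if it induces $\CS$ on $X$ and the elements of $X$ and $Y$ have different colors. Then $\Aut(\CT)[X]\le\Aut(\CS)$.

\begin{lemma}\label{la:address}
Let $\CT$ extend $\CS$, and let $\Aut(\CS)\in\mg_d$ be given. Suppose that a relation of $\CT$ assigns to each $y\in Y$ a nonempty set of \emph{addresses} in $X^2$, and that each address is assigned to at most $d$ elements of each color. Then $\Aut(\CT)\in\mg_d$, and it can be computed $d$-efficiently.
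\end{lemma}

\begin{proof}
Create $d$ \emph{slots} for every pair in $X^2$ and every color occurring in $Y$. For each $y$ and each of its addresses, put $y$ into an unused slot of this address and of its color. Form a structure on $X$ and the slots as follows. Each slot is related to the two entries of its address, and empty slots are marked. A triple of elements of $X$ and occupied slots receives the color and the equality pattern of the triple of $\CT$ that it represents.

The automorphisms of this structure induce exactly the automorphisms of $\CT$. They lie in the wreath product of $S_d$ with $\Aut(\CS)$, acting on pairs and colors. This is a known $\mg_d$-group, so Theorem~\ref{thm:sandwich} applies.
\end{proof}

We allow the arcs of a diagram to be \emph{labeled} by elements of $X$. The \emph{width} of a diagram is the largest number of arcs that leave one node and have the same label, or no label. For unlabeled diagrams it is the maximum out-degree.

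\begin{corollary}\label{cor:diagram}
Let $\CT$ extend $\CS$, and let $\Aut(\CS)\in\mg_d$ be given. Suppose that the new elements are the nodes of disjoint diagrams of width at most $d$, whose arcs and labels form a relation of $\CT$. Suppose also that there is only one diagram, or that each source has an address that it shares with no other source of its color. Then $\Aut(\CT)\in\mg_d$, and it can be computed $d$-efficiently.
\end{corollary}

\begin{proof}
Add the nodes in order of the length of a longest path from the source, using Lemma~\ref{la:address}. A unique source is simply a new fixed point. An arc from $\nu$ with label $x$ gives its head the address $(\nu,x)$, and an unlabeled arc gives it the address $(\nu,\nu)$.
\end{proof}

\section{Exploiting Small Ground Sets}\label{sec:diagrams}

\subsection{The Strategy}

To apply Corollary~\ref{cor:diagram}, we need diagrams that do not destroy any symmetry. A construction of diagrams is \emph{invariant} if every renaming of the ground set that takes one input to another extends to an isomorphism between the two diagrams. On sinks and labels, this isomorphism has to act as the renaming does. We prove the following two lemmas.

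\begin{lemma}\label{la:hyper}
For a nonempty family $\CE$ of subsets of a set of size at most $k$, a diagram for $\CE$ of width $k^{O(1)}$ can be constructed invariantly and $k$-efficiently.
\end{lemma}

\begin{lemma}\label{la:cosets}
Let $V$ be a set of size at most $k$, and let $J$ be a nonempty set of labeling cosets $\rho\Theta$ of $V$ with the same group $\Theta$. A diagram for $J$ of width $k^{O(1)}$ can be constructed invariantly and $k$-efficiently.
\end{lemma}

Invariance is meant within one run of the overall algorithm. The reason is that we simulate canonical labelings by a table, as follows. Suppose we can compute all isomorphisms between objects of some kind. We keep a list of pairwise non-isomorphic objects with ground sets of the form $[a]$. Given an object $\CX$, we look for an isomorphic member of the list, and add a copy of $\CX$ if there is none. The isomorphisms from $\CX$ to this member form a labeling coset with automorphism group $\Aut(\CX)$. The final table extends to a canonical form for all objects, and the run is the same as if we had used this canonical form from the start. Searching the table at most squares the number of operations.

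Both proofs follow the recursion of Luks \cite{Luks82}. As in \cite{Miller83,SW19}, the objects are grouped by their restrictions to the part of the ground set that has been processed. An instance has $m$ objects, a \emph{window} $A$, and a group acting on the window with orbits $O_1,\dots,O_\ell$. Its \emph{weight} is
\[w=m^2\sum_i|O_i|^e,\qquad e=c\log k,\]
for a sufficiently large constant $c$. Initially $w\le m^2k^{O(\log k)}$.

There are three kinds of steps. A \emph{splitting step} produces transitive instances of total weight at most $w$. A \emph{halving step} produces instances of total weight at most $w/2$. A \emph{restart} replaces the group by a smaller one and does not increase the weight. There are at most $\log k!$ restarts between two halving steps. So the recursion has depth $k^{O(1)}\log w$, each level has at most $w$ instances, and each instance has at most $\sqrt w$ objects. It therefore suffices that every single step is $k$-efficient.

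\subsection{Large Alternating Quotients}

\begin{lemma}\label{la:giant}
Let $\Theta$ be transitive on an ordered set $A$ of size $a$, where $2\le a\le k$. In polynomial time one can find one of the following.
\begin{enumerate}[label=(\roman*)]
\item\label{g:small} A number $r\ge2$ and a descending chain from $\Theta$ to a subgroup $\Theta'$, with all consecutive indices at most $k$. Here $|\Theta:\Theta'|\le r^{O(\log k)}$, and all orbits of $\Theta'$ have size at most $a/r$.
\item\label{g:giant} A transitive subgroup $\Theta'$ of index at most $k$, an epimorphism $\varphi\colon\Theta'\to\Alt(q)$ with $100<q\le k$, and distinct sets $B_1,\dots,B_q$ of size at most $a/10$. These sets cover $A$ and are permuted by $\Theta'$ according to $\varphi$. For every $5$-element set $T\subseteq[q]$, the union $B_T=\bigcup_{i\in T}B_i$ determines $T$, and the image of $\Theta'_{(A\setminus B_T)}$ under $\varphi$ contains $\Alt(T)$.
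\end{enumerate}
\end{lemma}

\begin{proof}
Take a block system on which $\Theta$ acts primitively, with $r\ge2$ blocks. If $r$ is bounded or the induced group has order less than $r^{1+\log r}$, its kernel gives \ref{g:small}.

Otherwise, we use Babai's form of the Cameron--Mar\'oti classification \cite[Theorem 3.2.1]{Babai16}. It finds in polynomial time a normal subgroup $\Theta'$ of index at most $r$ that acts on a system of blocks as $\Alt(q)$ acts on the subsets of $[q]$ of some fixed size. Let $\varphi\colon\Theta'\to\Alt(q)$ be this action. If $\Theta'$ is intransitive on $A$, we have \ref{g:small} with $r=2$. If $q\le100\log k$, the kernel of $\varphi$ has index at most $kq^q$ and gives \ref{g:small} with $r=q$. So assume that neither holds.

For $x\in A$, the image of $\Theta'_x$ is a proper subgroup of $\Alt(q)$ of index at most $k<\binom q{\lfloor q/10\rfloor}$. By \cite[Theorem 5.2A]{DM96}, there is a unique set $S(x)\subseteq[q]$ with $|S(x)|<q/10$ such that this image lies between the pointwise and the setwise stabilizer of $S(x)$. The sets $S(x)$ have a common size $s\ge1$, and every $s$-element set occurs equally often. Let $B_i=\{x\mid i\in S(x)\}$. All claims except the last one follow.

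For the last one we use the Unaffected Stabilizers Theorem \cite[Section 8.3]{Babai16}. It states that if a group of degree at most $k$ maps onto $\Alt(q')$, where $q'>\max\{8,2+\log k\}$, then so does the pointwise stabilizer of all points whose own stabilizers map onto $\Alt(q')$.

Let $S$ be an $s$-element set disjoint from $T$, and let $A_S=\{x\mid S(x)=S\}$. Apply the theorem to the preimage of $\Alt([q]\setminus S)$. It shows that the pointwise stabilizer of $A_S$ in the group $H=\varphi^{-1}(\Alt(T))$ maps onto $\Alt(T)$. This stabilizer is normal in $H$. If two normal subgroups of $H$ map onto the perfect group $\Alt(T)$, then so does their commutator, and hence their intersection. The sets $A_S$ cover $A\setminus B_T$, so the claim follows.
\end{proof}

\subsection{Diagrams for Hyperedges}

A nonempty family $\CF$ of $t$-element subsets of a $q$-element set is a \emph{$j$-design} if all $j$-element sets have the same \emph{degree}, that is, lie in the same number of members of $\CF$. The Ray-Chaudhuri--Wilson inequality \cite{RW75} states that a $2u$-design with $2u\le t\le q-u$ has at least $\binom qu$ members.

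\begin{proof}[Proof of Lemma~\ref{la:hyper}]
An instance consists of a window $A$, a labeling coset $\Lambda=\rho\Theta$ of $A$, and a family $\CE$ of $m$ subsets of $A$. Initially $\Lambda$ contains all labelings. Whenever we restrict a labeling coset, we renumber the labels in order. If $m=1$ or $|A|\le1$, a star is a diagram of width at most $2$.

\emph{Splitting.}
Suppose that $\Theta$ is intransitive. Let $A_1,\dots,A_\ell$ be the orbits of $\Aut(\Lambda)$, ordered by their least labels. For each $i$, group the hyperedges by their traces on $A_1\cup\dots\cup A_{i-1}$. For each group, recursively construct a diagram for its distinct traces on $A_i$. A sink of this diagram corresponds to a group for $i+1$, or to a hyperedge if $i=\ell$, and we join the diagrams accordingly. For each $i$, the new instances have at most $m$ objects in total. So this is a splitting step.

Now let $\Theta$ be transitive, put $a=|A|$, and apply Lemma~\ref{la:giant}. In case \ref{g:small}, the subcosets of $\Lambda$ along the chain form a tree of out-degree at most $k$. At each leaf $\lambda\Theta'$ we attach the diagram for $(A,\lambda\Theta',\CE)$, and we identify equal sinks. The total weight is at most $r^{O(\log k)}r^{1-e}w\le w/2$.

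In case \ref{g:giant}, the coset $\Lambda$ is the union of at most $k$ cosets $\Lambda_i$ of $\Theta'$. Each $\Lambda_i$ pulls $\{B_1,\dots,B_q\}$ back to a family $\CB_i$ of subsets of $A$, on which $\Aut(\Lambda_i)$ induces the alternating group. For $x,y\in\CE$ let
\[\Diff_i(x,y)=\{B\in\CB_i\mid x\cap B\ne y\cap B\}.\]
Let $t_i$ be the maximum of $\min\{|\Diff_i(x,y)|,\,q-|\Diff_i(x,y)|\}$ over all $x,y\in\CE$. Call $i$ \emph{bad} if $\binom q{t_i}>m^2$.

\emph{Case 1: Some $i$ is bad.}
For each bad $i$, let $\CF_i$ consist of those sets $\Diff_i(x,y)$, and complements of such sets, that have size $t_i$. Then $0<|\CF_i|\le m^2$, so $\CF_i$ is not a $t_i$-design. Let $j_i$ be minimal such that $\CF_i$ is not a $j_i$-design, and put $u=\lfloor(j_i-1)/2\rfloor$. Then $\CF_i$ is a $2u$-design. Since $t_i\le q/2$, we get $\binom qu\le m^2$. As $j_i\le2u+2$, it follows that
\[\binom q{j_i}\le q^2\binom qu^2\le q^2m^4 .\]
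So we can list the degrees of all $j_i$-element subsets of $\CB_i$. Let $\CX$ be the object consisting of $\Lambda$ and these degree functions, indexed by the bad subcosets. They are not constant, whereas $\Aut(\Lambda_i)$ is transitive on $j_i$-element subsets. Hence $\Aut(\CX)$ is a proper subgroup of $\Aut(\Lambda)$.

Isomorphisms between two such objects $\CX,\CX'$ with the same $\Theta$ can be computed $k$-efficiently. Let $U$ be the disjoint union of the families $\CB_i$, so that $|U|\le k^2$, and define $U'$ likewise. We first compute the bijections $U\to U'$ that preserve the partitions into families and the degree functions. To do so, apply Theorem~\ref{thm:sandwich} to the disjoint union of the two structures formed by these sets and their listed subsets. The required $\mg_{2k}$-group consists of all permutations of $U\uplus U'$ that permute the families and respect the numbers $j_i$. Then we intersect the result with the coset of bijections induced by $\Lambda\Lambda'^{-1}$, using Theorem~\ref{thm:hj}, and take the preimage.

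The table now gives a labeling coset with automorphism group $\Aut(\CX)$. We restart with this coset in place of $\Lambda$.

\emph{Case 2: No $i$ is bad.}
We construct a diagram for each $i$, join these to a common source, and identify equal sinks. Fix $i$ and omit it from $\CB_i$, $t_i$ and $\Diff_i$. A trace $x\cap B$ on $B\in\CB$ is \emph{light} if at most $m/(4k^2)$ hyperedges have this trace on $B$.

For each $B$, recursively construct a diagram for the light traces on $B$, if there are any. Its window is $B$, and its labeling coset is $\{\lambda\in\Lambda_i\mid B^\lambda=B_1\}[B]$. To each sink attach the diagram for the hyperedges with that trace, computed with $A$ and $\Lambda$. Summed over all $i$ and $B$, the instances of the first kind have weight at most $k^210^{-e}w\le w/4$. Those of the second kind have at most $m/(4k^2)$ objects each and at most $k^2m$ in total, so their weight is at most $w/4$.

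It remains to reach the family $\CE_0$ of hyperedges without light traces. We do this without recursion. These hyperedges have fewer than $4k^2$ different traces on each $B$. For a number $\ell$ chosen below, the nodes are the pairs $(I,\tau)$, where $I\subseteq\CB$, $|I|\le\ell$, and $\tau$ lists the traces of some $x\in\CE_0$ on the members of $I$. An arc extends $I$ by one member. So the out-degree is at most $4k^3$.

If $t\ge q/4$, let $\ell=q$. Each node with $I=\CB$ determines one hyperedge, to which we add an arc. The number of sets $I$ is $2^q\le\binom qt^4\le m^8$.

If $t<q/4$, let $\ell=2t+1$. Each $I$ is a union of two sets of size at most $t$ and at most one further member, so there are at most $q^{O(1)}m^4$ sets $I$. Every set $\Diff(x,y)$ has size at most $t$ or at least $q-t>2t$. Hence $|\Diff(x,y)|\le t$ is an equivalence relation on $\CE_0$. Let $\Dev(x)$ be the set of all $B\in\CB$ on which $x$ differs from at least half of the members of its class. By averaging, $|\Dev(x)|\le2t$.

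From a node $(I,\tau)$ with $|I|=\ell$, add an arc to each $x\in\CE_0$ that has the traces $\tau$ and satisfies $\Dev(x)\subseteq I$. Every $x\in\CE_0$ receives such an arc. Suppose that $x$ and $y$ receive arcs from the same node. They agree on more than $t$ members of $\CB$, so they lie in the same class. On each $B\notin I$, both agree with more than half of this class, and hence with each other. As $\CB$ covers $A$, we get $x=y$. Finally, we delete all nodes from which no hyperedge is reachable.

Thus Case 2 is a halving step. All steps are invariant and create out-degrees $k^{O(1)}$.
\end{proof}

\subsection{Diagrams for Cosets}

\begin{proof}[Proof of Lemma~\ref{la:cosets}]
We invert the labelings. An instance consists of disjoint sets $F,A\subseteq[k]$, a group $\Theta\le\Sym(F\cup A)$ preserving both, and a set $J$ of $m$ cosets $\Theta\sigma$ of injections $\sigma\colon F\cup A\to V$. We require that all these cosets have the same restriction to $F$. The window is $A$, and initially $F=\emptyset$. If $|A|\le1$, a member of $J$ is determined by the image of $A$. Then $m\le k$ and a star suffices.

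Suppose that $\Theta$ has several orbits $A_1,\dots,A_\ell$ on $A$. We split as in the previous proof. In round $i$, the cosets are grouped by their restrictions to $F'=F\cup A_1\cup\dots\cup A_{i-1}$. The distinct restrictions of a group to $F'\cup A_i$ form an instance with $F'$ in place of $F$ and window $A_i$.

Now let $\Theta$ be transitive on $A$, and put $a=|A|$. Apply Lemma~\ref{la:giant} to $\Theta[A]$ and take preimages. We can \emph{descend} to a subgroup of index $s\le k$ as follows. Replace every member of $J$ by its $s$ subcosets, and group these by their restrictions to $F$. This gives at most $s$ instances, with $sm$ objects in total. We join their diagrams to a new source, and add an arc from every subcoset to the member of $J$ that contains it.

In case \ref{g:small}, we descend along the chain. The total weight is at most $|\Theta:\Theta'|^2r^{1-e}w\le w/2$.

In case \ref{g:giant}, we descend to $\Theta'$, which multiplies the total weight by at most $k^2$. We rename $\Theta'$ to $\Theta$ and consider one of the resulting instances, again with $m$ objects and weight $w$. It suffices to reduce it to instances of total weight at most $w/(2k^2)$.

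Let $T_0=[5]$, let $B=B_{T_0}$, and let $\Theta_0$ be the stabilizer of the set $T_0$ under $\varphi$. The \emph{features} of $x\in J$ are the cosets $(\Theta_0\sigma)[F\cup B]$ for $\sigma\in x$. Each $x$ has at most $k^5$ features. A feature is \emph{light} if it belongs to at most $m/(6k^7)$ members of $J$.

\emph{Light features.}
The light features have at most $k^5$ different restrictions to $F$. Grouped by these, they form instances with window $B$. Since $|B|\le a/2$, their total weight is at most $k^{10}2^{-e}w\le w/(6k^2)$. To each sink we attach the diagram for the members of $J$ that have this feature. These instances have total weight at most $w/(6k^2)$ as well.

\emph{Cosets without light features.}
At most $6k^{12}$ features are not light. So Lemma~\ref{la:hyper} gives a diagram for the distinct feature sets of the remaining cosets. At each sink we still need a diagram for a set $J'$ of cosets that all have the same features.

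A feature $f=(\Theta_0\sigma)[F\cup B]$ determines the unordered family $\{B_i^\sigma\mid i\in T_0\}$. So the family $\CB=\{B_1^\sigma,\dots,B_q^\sigma\}$ is the same for all $\sigma\in x\in J'$. Let $L=\Theta_{(A\setminus B)}$, a normal subgroup of $\Theta_0$. The feature $f$ also determines the permutation group $\sigma^{-1}L\sigma$ on $(F\cup B)^\sigma$. Extend it by the identity to a group $\Gamma_f\le\Sym(V)$.

Let $x\in J'$, and choose $\sigma\in x$ whose restriction lies in $f$. Since $L$ fixes $A\setminus B$ pointwise, we have $\sigma\Gamma_f=L\sigma$. So $\Gamma_f$ fixes $x$. It acts on $\CB$ by even permutations, among them all even permutations of the five sets determined by $f$. Therefore the group $\Gamma$ generated by all $\Gamma_f$ fixes every member of $J'$ and induces $\Alt(\CB)$.

Let $K=\ker\varphi$. For a bijection $\beta\colon[q]\to\CB$, put
\[x_\beta=\{\sigma\in x\mid B_i^\sigma=\beta(i)\text{ for all }i\in[q]\}.\]
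This set is a coset of $K$ for all $\beta$ of one parity, and it is empty for all $\beta$ of the other parity. Let $J_\beta$ consist of the nonempty sets $x_\beta$ with $x\in J'$.

We check that all members of $J_\beta$ have the same restriction to $F$. Let $\sigma\in x_\beta$ and $\sigma'\in x'_\beta$. As $x$ and $x'$ have the same features, for every $5$-element set $T$ there is $\theta_T\in\Theta$ such that $\theta_T\sigma$ and $\sigma'$ agree on $F\cup B_T$. Then $\theta_T$ preserves $B_T$, so $\varphi(\theta_T)$ preserves $T$. All $\theta_T$ lie in one coset of the normal subgroup $\Theta_{(F)}$. If $\Theta_{(F)}$ maps onto $\Alt(q)$, this coset meets $K$. Otherwise $\Theta_{(F)}\le K$. Then $\varphi$ is constant on the coset, and its value preserves every $T$, so the coset lies in $K$. In both cases $(K\sigma)[F]=(K\sigma')[F]$.

Choose arbitrarily one bijection $\beta$ of each parity. Recursively construct diagrams for those of the two sets $J_\beta$ that are nonempty, with the group $K$. Rename each sink $x_\beta$ to $x$. Any other bijection of the same parity has the form $\beta\gamma$ with $\gamma\in\Gamma$, and $x_{\beta\gamma}=x_\beta\gamma$. So, by invariance of the recursion, another choice gives an isomorphic diagram, under an isomorphism that fixes all sinks. The construction is therefore invariant.

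Every orbit of $K$ on $A$ lies in some $B_i$. Hence these last instances, summed over all $J'$, have weight at most $10^{1-e}w\le w/(6k^2)$. This completes the halving step.
\end{proof}

\subsection{Adding Elements with Distinct Profiles}

We now return to large ground sets. The goal is to replace the addresses in Lemma~\ref{la:address} by arbitrary relations to the old elements.

\begin{lemma}\label{la:smalledges}
Let $\CE$ be a nonempty family of subsets of a set $X$, each of size at most $k$. A diagram for $\CE$ with labels in $X$ and width $k^{O(1)}$ can be constructed invariantly and $k$-efficiently.
\end{lemma}

\begin{proof}
Let $m=|\CE|$, and let $m_x$ be the number of members containing $x$. For each $x$ with $0<m_x\le m/(2k)$, recursively construct a diagram for these members, and join it to the source by an arc labeled $x$. The members not yet reached lie in the set of all $x$ with $m_x>m/(2k)$. This set has at most $2k^2$ elements, so Lemma~\ref{la:hyper} applies to them. The recursive calls satisfy $\sum m_x^2\le km\cdot m/(2k)=m^2/2$. Hence there are $O(m^2)$ calls in total.
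\end{proof}

Let $\CT$ be a structure on $X\uplus Y$. The \emph{profile} of $y\in Y$ is the function that maps each $x\in X$ to the color of $(y,x,x)$.

\begin{theorem}\label{thm:profile}
Let $\CT$ extend $\CS$, and let $\Aut(\CS)\in\mg_d$ be given. Suppose that at most $d$ new elements have the same profile. Then $\Aut(\CT)\in\mg_d$, and it can be computed $d$-efficiently.
\end{theorem}

\begin{proof}
The pointwise stabilizer of $X$ in $\Aut(\CT)$ has orbits of size at most $d$. So $\Aut(\CT)\in\mg_d$.

Apply Theorem~\ref{thm:sandwich} to $\CS$ and $\Aut(\CS)$. It gives a diagram $R$ for $X$ and the automorphism group of $\CS_0=\CS\cup R$. Let $k=(d+\log|X|)^{O(1)}$ exceed $d$ and the maximum degree of $R$. Then $\Aut(\CS_0)\in\mg_k$.

For a node $\nu$ of $R$, let $X_\nu$ be the set of sinks reachable from it. We add to $\CS_0$ all pairs $(\nu,f)$, where $f$ is the restriction of a profile to $X_\nu$. We do this in stages, ordered by the length of a longest path from $\nu$ to a sink.

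For a sink $\nu$, the pair gets the address $(\nu,\nu)$ and the color $f(\nu)$, and Lemma~\ref{la:address} applies. For any other $\nu$, the pair $(\nu,f)$ is determined by the set
\[\{\nu\}\cup\{(\nu',f[X_{\nu'}])\mid\nu\to\nu'\text{ is an arc of }R\}\]
of at most $k$ earlier elements, and we relate it to the members of this set. Lemma~\ref{la:smalledges} gives a diagram for the sets of one stage. We add this diagram using Corollary~\ref{cor:diagram}, and then discard its inner nodes. By invariance, restricting the computed group gives exactly the automorphism group of the structure without the inner nodes. This group acts faithfully on $\CS_0$, so it lies in $\mg_k$. In particular, the parameter does not grow from stage to stage.

The pairs $(\nu,f)$ for the source $\nu$ are the profiles. We use them as addresses for the elements of $Y$, and add $Y$ with all relations of $\CT$ by Lemma~\ref{la:address}. Every automorphism of $\CT$ restricts to an element of $\Aut(\CS)$. It therefore acts on $R$ and on all pairs $(\nu,f)$, and extends to the final structure. So the restriction of the final group to $X\uplus Y$ is $\Aut(\CT)$.
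\end{proof}

\section{Isomorphism Test for Graphs Excluding a Topological Subgraph}\label{sec:iso}

We begin with the lemma that removes unnecessary automorphisms from a component.

\begin{lemma}\label{la:frattini}
Let $\Gamma$ be a permutation group with an invariant set $S$ of size less than $h$. In polynomial time one can find a $\mg_h$-group $\Gamma'\le\Gamma$ with $\Gamma'[S]=\Gamma[S]$.
\end{lemma}

\begin{proof}
While $K=\Gamma_{(S)}$ has a Sylow subgroup $P$ that is not normal, replace $\Gamma$ by the normalizer of $P$. This is a proper subgroup, and by the Frattini argument it induces the same group on $S$. In the end $K$ is nilpotent. The product of its Sylow subgroups for the primes $p\ge h$ is a normal Hall subgroup of $\Gamma$. Let $\Gamma'$ be a complement. Every composition factor of $\Gamma'$ is a composition factor of $\Gamma[S]$ or has prime order less than $h$.
\end{proof}

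Let $t$ be as in Theorem~\ref{thm:closure}. A \emph{piece} is a pair $P=(H,S)$, where $H$ is a connected graph excluding $K_h$ as a topological subgraph, $S\subseteq V(H)$ has size less than $h$, and $H-S$ is nonempty and connected. We call $S$ the \emph{separator} of $P$. Isomorphisms of pieces have to preserve it.

Apply Theorem~\ref{thm:closure}(b) to $H-S$ to obtain $\chi$ and $X$. We call the vertices in $X$ the \emph{roots} of $P$, and $D=\cl_t^H(X\cup S)$ its \emph{bag}. For each component $Z$ of $H-D$, the pair $(H[Z\cup N(Z)],N(Z))$ is a piece by Theorem~\ref{thm:closure}(a). These pieces are the \emph{children} of $P$. The construction is isomorphism-invariant. Applied repeatedly to $(G,\emptyset)$, it produces at most $n$ pieces, because their root sets are nonempty and disjoint.

We process the pieces in increasing order of $|V(H)\setminus S|$ and sort them into isomorphism \emph{types}. For each type we store
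\begin{itemize}
\item a representative $P$, with separator $S_P$ and a labeling $\rho_P$ of $S_P$,
\item an isomorphism $\iota_Q\colon P\to Q$ for each piece $Q$ of this type, and
\item a $\mg_h$-group $\Gamma_P\le\Aut(P)$ with $\Gamma_P[S_P]=\Aut(P)[S_P]$.
\end{itemize}
This gives each processed piece $Q$ a labeling coset
\[\Lambda_Q=(\iota_Q[S_P])^{-1}\,\Gamma_P[S_P]\,\rho_P\]
of its separator. A bijection between the separators of $Q$ and $Q'$ extends to an isomorphism if and only if the pieces have the same type and the bijection takes $\Lambda_Q$ to $\Lambda_{Q'}$.

\begin{lemma}\label{la:compare}
For $i=1,2$, let $(H_i,S_i)$ be a piece with bag $D_i$ and a root $v_i$, and suppose that its children have been processed. Let $\Phi$ be the group of automorphisms of the disjoint union $H=H_1\uplus H_2$ that preserve $\{v_1,v_2\}$ and $S_1\cup S_2$. Put $D=D_1\cup D_2$. Then a subgroup $\Phi'\le\Phi$ with $\Phi'[D]=\Phi[D]$ can be computed $h$-efficiently.
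\end{lemma}

\begin{proof}
\emph{Step 1: The bags.}
Let $X_i$ and $\chi_i$ be the root set and the pair-coloring of $(H_i,S_i)$. We start with the uncolored structure on $\{v_1,v_2\}$ and extend it by the following layers. What a new element \emph{records} is encoded in its profile.
\begin{enumerate}
\item The vertices of $S_1\cup S_2$. Each records the vertex $v_i$ of its piece.
\item The parts of the successive partitions that arise in computing $\cl_t^{(H_i-S_i,\chi_i)}(\{v_i\})$, with one layer per partition. A part of the initial partition records $v_i$, and also its color or the individualized vertex it consists of. Every later part records the part of the preceding partition that contains it. After a round of Color Refinement, it also records the numbers of pairs of each kind from one of its vertices into each preceding part.
\item The vertices of $X_i\setminus\{v_i\}$. Each records its singleton part, which exists by Theorem~\ref{thm:closure}(b).
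\item In the same way, the parts that arise in computing $\cl_t^{H_i}(X_i\cup S_i)$, followed by the remaining vertices of $D_i$.
\item The distinct separators of the children. Each records its vertices.
\end{enumerate}
There are $O(n)$ layers. In each of them at most $t$ elements share a profile. So Theorem~\ref{thm:profile}, applied layer by layer, computes the automorphism group of the resulting structure, and this group lies in $\mg_t$. Every element of $\Phi$ induces an automorphism of this structure.

\emph{Step 2: The set of children.}
Call two children \emph{twins} if they have the same separator, the same type and the same labeling coset. An \emph{item} is a class of twins. Its color consists of the type and the size of the class.

Items with the same separator and the same color are distinguished by their labeling cosets. Lemma~\ref{la:cosets} gives a diagram of width $h^{O(1)}$ for them. We give its source this color, use the separator as its address, and add all these diagrams by Corollary~\ref{cor:diagram}. Let $\Delta$ be the restriction of the resulting group to $D$ and the items. Then $\Delta\in\mg_k$ for some $k=h^{O(1)}$, and $\Delta$ preserves the colors of the items. Since the diagrams are invariant, $\Delta$ contains the group that $\Phi$ induces on $D$ and the items.

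\emph{Step 3: The interior of the children.}
For each item $I$, let $P_I$ be the representative of its type, and let $\iota_I$ be the stored isomorphism from $P_I$ to one member of $I$. We define a structure $\CS$ on
\[D\uplus\{(I,u)\mid I\text{ an item},\ u\in V(P_I)\}.\]
On $D$, it carries the graph $H[D]$ and marks the sets $D$, $\{v_1,v_2\}$ and $S_1\cup S_2$. For each $I$, it carries a copy of the piece $P_I$, marked with the color of $I$. It also has a relation for lying in the same copy. Finally, it links $(I,u)$ to $u^{\iota_I}\in D$ for every vertex $u$ in the separator of $P_I$.

Every automorphism of $\CS$ agrees on $D$ with an element of $\Phi$, which we can construct. Indeed, it maps each item to an item with equally many members, and it provides an isomorphism between them that agrees with its action on $D$. We match the twins in any order.

Let $\Gamma$ be the group of all permutations that act on $D$ as some $\delta\in\Delta$ and map each $(I,u)$ to $(I^\delta,u^{\gamma_I})$, for arbitrary elements $\gamma_I\in\Gamma_{P_I}$. This is an extension of a product of $\mg_h$-groups by $\Delta$, so $\Gamma\in\mg_k$.

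Let $\alpha\in\Phi$, and let $\delta\in\Delta$ be the permutation that it induces. For each item $I$, the map $\alpha$ takes the labeling coset of $I$ to that of $I^\delta$. So $\iota_I\alpha\iota_{I^\delta}^{-1}$ agrees on the separator of $P_I$ with some $\gamma_I\in\Gamma_{P_I}$. These choices define an element of $\Gamma\cap\Aut(\CS)$ that agrees with $\alpha$ on $D$.

Theorem~\ref{thm:sandwich} computes a group $\Gamma'$ with $\Gamma\cap\Aut(\CS)\le\Gamma'\le\Aut(\CS)$. We have shown that both bounds restrict to $\Phi[D]$ on $D$. Hence $\Gamma'[D]=\Phi[D]$. We obtain $\Phi'$ by lifting the generators of $\Gamma'$ to $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
By comparing connected components, we may assume that both input graphs $G_1,G_2$ are connected. Generate the at most $2n$ pieces from $(G_1,\emptyset)$ and $(G_2,\emptyset)$, and process them in the order given above.

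To compare a new piece with a representative, apply Lemma~\ref{la:compare} to every pair of roots. The two pieces are isomorphic if and only if, for some pair, a generator of $\Phi'$ exchanges the two roots. Such a generator provides the isomorphism to be stored.

Suppose the new piece $P$, with bag $D$, starts a new type. Apply Lemma~\ref{la:compare} to two copies of $P$, with a fixed root $v$ in the first copy and each root $v'$ in the second. This gives an automorphism of $P$ mapping $v$ to $v'$ whenever there is one. For $v'=v$, the stabilizer of $v$ in $\Phi'$ gives a subgroup of $\Aut(P)_v$ that induces all of $\Aut(P)_v[D]$. Together these generate a subgroup of $\Aut(P)$ that induces $\Aut(P)[D]$ on the bag, and hence $\Aut(P)[S_P]$ on the separator. Lemma~\ref{la:frattini} turns it into the required group $\Gamma_P$.

The stored data consist of bijections and permutation groups on vertices of the input graphs, and the stored groups lie in $\mg_h$. So neither the size of the instances nor the parameter grows with the depth of the decomposition. There are $n^{O(1)}$ applications of Lemma~\ref{la:compare}, and the whole algorithm is $h$-efficient. The graphs are isomorphic if and only if $(G_1,\emptyset)$ and $(G_2,\emptyset)$ receive the same type.
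\end{proof}

The algorithm allows vertex colors. So, by individualization, it also computes generators of the automorphism group within the same time bound.

\section{Conclusion}

Up to a factor of $h^{O(\log h)}n^{O(1)}$, isomorphism testing for graphs without a subdivision of $K_h$ is no harder than for graphs of degree $(h+\log n)^{O(1)}$. With Theorem~\ref{thm:ycl}, this gives one algorithm that is fixed-parameter tractable and quasipolynomial in the parameter. The same holds for the Hadwiger number, the tree-width and the genus, since each of them bounds $h$ polynomially.

Three questions remain open. First, the reduction is not polynomial. It pays a factor $h^{O(\log h)}$ for enumerating groups without large alternating factors and for intersecting cosets. Can this be avoided, so that every future improvement for bounded degree carries over? Second, the algorithm does not compute canonical forms, since it relies on an isomorphism oracle and on tables of representatives. Third, the exponent of $n$ is an absolute but large constant, and our methods do not seem able to bring it close to one.

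\end{document}
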